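\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hh}{\tfrac12}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\sinc}{sinc}
\numberwithin{equation}{section}

\begin{document}

\title[The box minorant problem]{The Beurling-Selberg Minorant Problem for Boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 41A30, 41A63. Secondary 41A29, 41A44, 42B10}
\keywords{Exponential type, extremal functions, box minorants, critical dimension, quadrature.}

\begin{abstract}
We determine which boxes in $\R^N$ have a minorant with positive integral and Fourier transform supported in $[-1,1]^N$. If the sides are $2r_1,\dots,2r_N$, the condition is $\ep(r_1)+\dots+\ep(r_N)<1$, where $\ep(r)$ is the value of an extremal problem in one variable. The same law holds for products of Euclidean balls. We deduce that the critical dimension for the cube $[-1,1]^N$, previously known to lie between $5$ and $717$, is exactly $14$. We also find extremal minorants for an open set of boxes in dimensions $2$, $3$ and $4$, the critical side length up to $o(1)$ as $N\to\infty$, and an asymptotic formula for the $N$th root of the extremal integral for cubes of side $o(N)$. An application gives the sharp bound for the holes in positive cubature formulas on the torus.
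\end{abstract}

\maketitle

\section*{Introduction}

A continuous integrable function $F:\R^N\to\R$ extends to an entire function of exponential type at most $2\pi$ in each variable precisely when its Fourier transform
\[
\widehat F(t)=\int_{\R^N}F(x)e^{-2\pi i x\cdot t}\dd x
\]
is supported in $[-1,1]^N$. Given $f:\R^N\to\R$, the minorant problem of Beurling and Selberg asks for the largest integral of such a function subject to $F\le f$. The basic example is the characteristic function $\chi_Q$ of a box $Q$. Here $F=0$ is always a minorant, so the first question is whether anything better exists. We write $\nu_N(r)$ for the extremal integral when $Q=(-r,r)^N$, and we put
\[
\varrho_N=\inf\{r:\nu_N(r)>0\}.
\]

In one variable the theory is well developed. Selberg \cite{S} constructed minorants of intervals, which are extremal when the length is an integer (see also \cite{V}). The extremal functions for every length are in Littmann \cite{Lit}, and $\varrho_1=\hh$. Carneiro, Littmann and Vaaler \cite{CLV} solved the problem for the Gaussian and, by subordination, for a large class of even functions. They singled out the case of several variables as a difficult branch of the subject. Most exact results there concern radial functions with spectrum in a ball, which reduce to one variable; see Holt and Vaaler \cite{HV}, Carneiro and Littmann \cite{CL}, and Gon\c{c}alves \cite{G}, who found the critical radius for minorants of a ball.

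Symmetry gives no such reduction for a box, and a product of minorants need not be a minorant. Selberg combined majorants and minorants of intervals to show that $\varrho_N\le N-\hh$ (see \cite{CEGK}). Functions of this kind are a standard tool in Diophantine approximation \cite{BMV}. A construction of Kunis, M\"oller, Peter and von der Ohe \cite{KMPO} gives $\varrho_N\ll\log N$, and they refer to \cite{OU} for an indication that some growth with $N$ is unavoidable. The closest work to ours is that of Carruth, Elkies, Gon\c{c}alves and Kelly \cite{CEGK}, who asked for which $N$ and $r$ one has $\nu_N(r)>0$. They showed that there is a largest dimension $N_c$ with $\nu_{N_c}(1)>0$, and that
\[
5\le N_c\le 717 .
\]
They also recorded that no extremal result was known for boxes with $N\ge2$.

The paper has three parts. In the first we answer the existence question for every box in every dimension, and more generally for every product of balls. Each factor contributes a number $\ep$ depending on that factor alone, and a minorant with positive integral exists if and only if these numbers have sum less than $1$.

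In the second part we evaluate $\ep$. We prove that $N_c=14$, we give explicit extremal minorants for small boxes, and we show that
\begin{equation}\label{threshold}
2\pi\varrho_N=\log N+\hh\log\log N+\hh\log(32\pi)+o(1).
\end{equation}

The third part concerns the size of the extremal integral. Selberg's minorant captures almost all of the volume when $r/N\to\infty$. We treat the opposite range $N/r\to\infty$, where the answer is governed by an elliptic integral. For example, if in addition $r/\log N\to\infty$, then
\begin{equation}\label{loss}
\nu_N(r)=\Bigl(2r-\frac{2+o(1)}{\pi^2}\log\frac Nr\Bigr)^N .
\end{equation}
We end with an application to cubature formulas. The exact values of $\nu_N(1)$ for $2\le N\le14$ are not determined here.

Throughout, $\sinc x=\sin(\pi x)/(\pi x)$, and an integral without limits is over the whole space.

\section*{Part I: The Criterion}
\section{The Minorant Problem for Products of Balls}

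Let $\E_d$ be the space of real, continuous, integrable functions on $\R^d$ whose Fourier transform is supported in the closed unit ball, and let $\E=\E_1$. For $r>0$ we call $(u,h)$ an {\it $r$-pair} if $u$ and $h$ are nonnegative elements of $\E_d$, $u$ is not identically zero, and
\[
u(x)\le h(x)\quad\text{for } |x|\ge r .
\]
We define
\begin{equation}\label{defeps}
\ep_d(r)=\inf\Bigl\{\int h\Big/\!\int u\ :\ (u,h)\text{ is an $r$-pair}\Bigr\},\qquad \ep(r)=\ep_1(r).
\end{equation}
Then $0\le\ep_d(r)\le1$, and $\ep_d$ is nonincreasing.

Write $\R^N=\R^{d_1}\times\dots\times\R^{d_n}$ and
\[
Q=\{(x_1,\dots,x_n):|x_i|<r_i\text{ for } i=1,\dots,n\}.
\]
A real, continuous, integrable function $F$ is {\it admissible} for $Q$ if $F\le\chi_Q$ and $\widehat F$ is supported in the product of the closed unit balls of the spaces $\R^{d_i}$. Let $\nu(Q)$ be the supremum of $\int F$ over admissible $F$. Boxes are the case $d_1=\dots=d_n=1$. A spectrum with radii $\delta_i$ reduces to this setting on replacing $r_i$ by $\delta_ir_i$.

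\begin{theorem}\label{thmA}
We have $\nu(Q)>0$ if and only if
\begin{equation}\label{criterion}
\ep_{d_1}(r_1)+\dots+\ep_{d_n}(r_n)<1 .
\end{equation}
In particular, $\nu_N(r)>0$ if and only if $N\ep(r)<1$.
\end{theorem}

Sufficiency comes from the functions
\begin{equation}\label{sieve}
F(x)=\prod_{i=1}^n u_i(x_i)-\sum_{i=1}^n h_i(x_i)\prod_{j\ne i}u_j(x_j),
\end{equation}
where $(u_i,h_i)$ is an $r_i$-pair. If $|x_i|\ge r_i$ then $F\le(u_i-h_i)\prod_{j\neq i}u_j\le0$. Hence
\begin{equation}\label{sieve2}
F\le\chi_Q\prod_{i=1}^n u_i,\qquad
\int F=\Bigl(1-\sum_{i=1}^n\frac{\int h_i}{\int u_i}\Bigr)\prod_{i=1}^n\int u_i .
\end{equation}
The shape \eqref{sieve} is familiar from lower bound sieves, and both Selberg's box minorant and the function in \cite{KMPO} have this shape. The content of Theorem \ref{thmA} is that when all functions \eqref{sieve} fail, so does every other function.

\section{Dual Functionals}

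Fix $d$ and $r$, and let $\cc$ be the cone of those $f\in\E_d$ with $f(x)\ge0$ for $|x|\ge r$. We first show that the sign of $u$ inside the ball plays no role in \eqref{defeps}.

\begin{lemma}\label{lemRelax}
If $u\in\cc$, $h-u\in\cc$, and $h\ge0$ on $\R^d$, then $\int h\ge\ep_d(r)\int u$.
\end{lemma}

\begin{proof}
We may assume that $\int u>0$ and, after averaging over the orthogonal group, that $u$ and $h$ are radial. Then $u(x)=U(|x|^2)$, where $U$ is entire and $z\mapsto U(z^2)$ has exponential type at most $2\pi$. Let $t_1,\dots,t_m$ be the zeros of $U$ in $[0,r^2]$, with multiplicity, and write $U=pV$ with $p(t)=\prod(t-t_j)$. The function $V$ is nonnegative on $[r^2,\infty)$ and has no zero in $[0,r^2]$, so $V\ge0$ on $[0,\infty)$. Since $t-t_j=(t-r^2)+(r^2-t_j)$, we have
\[
p(t)=\sum_k c_k(t-r^2)^k\quad\text{with } c_k\ge0 .
\]
Let $p_0$ be the sum of the terms with $k$ even, and put $u_0(x)=p_0(|x|^2)V(|x|^2)$ and $g=u_0-u$. Then $u_0\ge0$ everywhere, $g\ge0$ for $|x|\le r$, and $g\le0$ for $|x|\ge r$. In particular $u_0$ is bounded and integrable. As $p_0/p$ is bounded near infinity, the entire function $(p_0V)(z_1^2+\dots+z_d^2)$ is $O(e^{(2\pi+\delta)|z|})$ for every $\delta>0$. Thus $u_0\in\E_d$ by the Paley-Wiener theorem.

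It follows that both $(u_0,h)$ and $(u_0,h+g)$ are $r$-pairs. If $\int g\ge0$, the first gives $\int h\ge\ep_d(r)\int u_0\ge\ep_d(r)\int u$. If $\int g<0$, the second gives
\[
\int h\ge\ep_d(r)\int u-\bigl(1-\ep_d(r)\bigr)\int g\ge\ep_d(r)\int u .\qedhere
\]
\end{proof}

Let $0\le\eta<1$. A linear functional $A$ on $\E_d$, continuous in the $L^1$-norm, is a {\it dual functional of level $\eta$} if $A(f)\ge0$ for every nonnegative $f\in\E_d$, and
\begin{equation}\label{dual}
A(f)\le\int f\quad\text{and}\quad(1-\eta)A(f)\le\int f\qquad\text{for all } f\in\cc .
\end{equation}

We shall need a function $\Psi_d\in\E_d$ with $\Psi_d(x)\ge(1+|x|)^{-d-1}$. A suitable multiple of the convolution of $(1+|x|)^{-d-1}$ with a nonzero nonnegative element of $\E_d$ has this property.

\begin{lemma}\label{lemDual}
Let $0\le\eta<1$. A dual functional of level $\eta$ exists if and only if $\eta\le\ep_d(r)$. In that case there is one whose norm is at most a constant $C_d$ depending only on $d$.
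\end{lemma}

\begin{proof}
If $A$ is such a functional and $(u,h)$ is an $r$-pair, then
\begin{equation}\label{weak}
\int(h-u)\ge(1-\eta)A(h-u)\ge-(1-\eta)A(u)\ge-(1-\eta)\int u .
\end{equation}
Hence $\ep_d(r)\ge\eta$.

Conversely, suppose that $\eta\le\ep_d(r)$. For $f\in\E_d$ put
\[
\mathfrak p(f)=\inf\Bigl\{\int u+\frac1{1-\eta}\int w\ :\ u,w\in\cc,\ f\le u+w\text{ on }\R^d\Bigr\}.
\]
Every $f\in\E_d$ equals its convolution with a fixed Schwartz function, so $|f|$ is bounded by a fixed multiple of $|f|*\Psi_d\in\E_d$. Therefore $\mathfrak p(f)\le C_d\|f\|_1$. If $u,w\in\cc$ and $h=u+w\ge0$, then
\[
(1-\eta)\int u+\int w=\int h-\eta\int u\ge0 .
\]
This is trivial when $\int u\le0$, and otherwise it follows from Lemma \ref{lemRelax}. Thus $\mathfrak p(0)=0$. It follows that $\mathfrak p$ is finite, subadditive and positively homogeneous. The Hahn-Banach theorem gives a linear functional $A\le\mathfrak p$, which has norm at most $C_d$. If $f\ge0$ then $A(-f)\le\mathfrak p(-f)\le0$. If $f\in\cc$, the choices $(u,w)=(f,0)$ and $(u,w)=(0,f)$ give \eqref{dual}.
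\end{proof}

We now pass to products. Let $F$ be admissible for $Q$, and write $x=(x_1,x')$. Since $F$ equals its convolution in $x'$ with a Schwartz function, the map $x'\mapsto F(\cdot,x')$ is continuous into $L^1(\R^{d_1})$. By Fubini's theorem and Fourier uniqueness, each slice $F(\cdot,x')$ belongs to $\E_{d_1}$. Also, for bounded measurable $\alpha$, the function $x'\mapsto\int F(x_1,x')\alpha(x_1)\dd x_1$ is continuous and integrable, with spectrum in the product of the remaining unit balls. So we may integrate $F$ against a product of bounded functions one variable at a time, in any order, and every slice that occurs lies in the corresponding space $\E_{d_i}$.

By the Hahn-Banach theorem, every dual functional has the form $A(f)=\int f\alpha$ with $\alpha$ real and $\|\alpha\|_\infty=\|A\|$.

\begin{lemma}\label{lemTensor}
For each $i$ let $f\mapsto\int f\alpha_i$ be a dual functional of level $\eta_i$ for the dimension $d_i$ and the radius $r_i$. If $F$ is admissible for $Q$, then
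\[
\int F\le\Bigl(1-\sum_{i=1}^n\eta_i\Bigr)\int F(x)\prod_{i=1}^n\alpha_i(x_i)\dd x .
\]
\end{lemma}

\begin{proof}
Put $\beta_i=1-\alpha_i$ and $\gamma_i=\beta_i+\eta_i\alpha_i$, regarded as functions of $x_i$. Expanding $\prod(\alpha_i+\beta_i)$ we get
\begin{equation}\label{identity}
1=\Bigl(1-\sum_i\eta_i\Bigr)\prod_i\alpha_i+\sum_i\gamma_i\prod_{j\ne i}\alpha_j
+\sum_{|S|\ge2}\ \prod_{i\in S}\beta_i\prod_{j\notin S}\alpha_j ,
\end{equation}
where $S$ runs over subsets of $\{1,\dots,n\}$. Consider a product $\prod\psi_i$ occurring in one of the last two sums. Let $X_i=\R^{d_i}$ if the $i$th factor is $\alpha_i$, and $X_i=\{|x_i|\ge r_i\}$ if it is $\beta_i$ or $\gamma_i$. By the definition of a dual functional, $\int f\psi_i\le0$ whenever $f\in\E_{d_i}$ and $f\le0$ on $X_i$. At least one factor is a $\beta_i$ or a $\gamma_i$, so $F\le0$ on $X_1\times\dots\times X_n$. Integrating one variable at a time, we find that $\int F\prod\psi_i\le0$. The lemma follows on integrating $F$ against \eqref{identity}.
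\end{proof}

\section{Proof of Theorem \ref{thmA}}

Write $\ep_i=\ep_{d_i}(r_i)$. If \eqref{criterion} holds, choose $r_i$-pairs with $\sum\int h_i/\int u_i<1$. The functions $u_i$ are bounded, so by \eqref{sieve2} a positive multiple of \eqref{sieve} is admissible and has positive integral.

Suppose instead that $\sum\ep_i\ge1$. Let $0<\delta<1$ and put $\eta_i=(1-\delta)\ep_i/\sum_j\ep_j$. Then $\eta_i\le\ep_i$, $\eta_i<1$ and $\sum\eta_i=1-\delta$. By Lemmas \ref{lemDual} and \ref{lemTensor}, every admissible $F$ satisfies
\[
\int F\le\delta\,C_{d_1}\cdots C_{d_n}\|F\|_1 .
\]
Letting $\delta\to0$ gives $\nu(Q)=0$.\qed

\section*{Part II: The Function $\ep(r)$}
\section{Extremal Minorants and the Critical Dimension}

Poisson summation over $\Z+\hh$ shows that $\ep(r)=1$ for $r\le\hh$. In the next range we can solve the minorant problem completely. Let $r_*=0.783\ldots$ be the root in $(\hh,1)$ of
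\[
\sum_{n=1}^\infty\frac1{n^2-r^2}=\frac{\pi^2}3 .
\]

\begin{theorem}\label{thmB}
If $\hh<r\le r_*$ then $\ep(r)=(1-\pi r\cot\pi r)^{-1}$. If $Q$ is a box with $\hh<r_i\le r_*$ for all $i$, then
\begin{equation}\label{exact}
\nu(Q)=\max\Bigl\{0,\ 1-\sum_{i=1}^N\frac1{1-\pi r_i\cot\pi r_i}\Bigr\}.
\end{equation}
When this is positive, an extremal minorant is given by \eqref{sieve} with
\begin{equation}\label{explicit}
u_i(x)=\sinc^2x,\qquad
h_i(x)=\sinc^2x+\frac{r_i^2\bigl(\cos\pi x+(\kappa_i-1)\sinc x\bigr)^2}{\kappa_i^2\,(x^2-r_i^2)},
\end{equation}
where $\kappa_i=1-\pi r_i\cot\pi r_i$.
\end{theorem}

In particular, for $N=2,3,4$ the number $\varrho_N$ is the root in $(\hh,1)$ of the equation $1-\pi r\cot\pi r=N$. This gives $\varrho_2=0.6457\ldots$, $\varrho_3=0.7285\ldots$ and $\varrho_4=0.7816\ldots$.

Our next result identifies the critical dimension of \cite{CEGK}.

\begin{theorem}\label{thmC}
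We have
\begin{equation}\label{kappa}
\frac1{\ep(1)}=\min_{0<b<1/2}\Bigl\{1+\frac{1-b^2}{2b^2}\Bigl(1+\frac{2\pi b}{\sin2\pi b}\Bigr)\Bigr\},
\end{equation}
and this number lies strictly between $14$ and $15$. Hence $\nu_N(1)>0$ if and only if $N\le14$.
\end{theorem}

Numerically the minimum is $14.19\ldots$. For large $r$ we have the following.

\begin{theorem}\label{thmD}
As $r\to\infty$ we have $\ep(r)\sim8\pi\sqrt r\,e^{-2\pi r}$. Consequently \eqref{threshold} holds as $N\to\infty$.
\end{theorem}

For comparison, the least proportion of the $L^2$-mass of a function of type $\pi$ that lies outside $[-r,r]$ is asymptotic to $4\pi\sqrt r\,e^{-2\pi r}$, by a theorem of Fuchs \cite{Fu}. We do not use that result.

\section{Quadrature Formulas}

The following formulas belong to the theory of de Branges \cite{dB}. The case of a linear polynomial is the one used in \cite{Lit}. We include a short proof.

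\begin{lemma}\label{lemQuad}
Let $P(w)$ be $w+\gamma$ or $w^2+\gamma w+1$, with $\gamma>0$. Let $\phi(x)=\pi x+\arg P(ix)$, where the argument is continuous and vanishes at $0$. Then $\phi'>\pi$, and for all $f\in\E$ and $\theta\in\R$,
\[
\int f=\sum_{\phi(x)\equiv\theta\ (\mathrm{mod}\ \pi)}\frac{\pi f(x)}{\phi'(x)} .
\]
\end{lemma}

\begin{proof}
The zeros of $P$ lie in the open left half plane. Hence $B(z)=P(iz)/P(-iz)$ is a finite Blaschke product for the upper half plane. We have $e^{2i\phi(x)}=e^{2\pi ix}B(x)$, so $\phi'>\pi$. The function $e^{2\pi iz}f(z)$ lies in the Hardy space $H^1$ of the upper half plane. Therefore $\int fe^{2ik\phi}=0$ for integers $k\ge1$, and by conjugation for $k\le-1$. Define $g(s)=\pi f(x)/\phi'(x)$, where $\pi s=\phi(x)$. This function is continuous and integrable, and it has bounded variation because $f'$ is integrable. We have shown that $\widehat g(k)=0$ for integers $k\ne0$, while $\widehat g(0)=\int f$. Now apply Poisson summation to $g$.
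\end{proof}

We also record that, for $\sigma>0$,
\begin{equation}\label{concave}
p\mapsto\frac p{p^2+\sigma}\quad\text{is concave on }[0,\sqrt{3\sigma}\,].
\end{equation}

\section{Proof of Theorem \ref{thmB}}

Let $\hh<r\le r_*$, and put
\[
\kappa=1-\pi r\cot\pi r>1,\qquad U(x)=\sinc x,\qquad V(x)=\cos\pi x+(\kappa-1)U(x).
\]
Then $V(0)=\kappa$ and $V(\pm r)=0$. Apply Lemma \ref{lemQuad} with $P(w)=w+(\kappa-1)/\pi$ and $\theta=0$. The nodes are the real zeros of $|P(ix)|\sin\phi(x)=xV(x)$. Since $0<\phi(r)<3\pi/2$, we have $\phi(r)=\pi$, and so $0$ is the only node in $(-r,r)$. Its weight is $1-1/\kappa$. Together with Poisson summation this gives
\begin{equation}\label{twoquad}
\int f=f(0)+\sum_{n\ne0}f(n)=\Bigl(1-\frac1\kappa\Bigr)f(0)+\sum_{V(x)=0}\frac{\pi f(x)}{\phi'(x)}
\end{equation}
for $f\in\E$, where all the nodes in the two sums satisfy $|x|\ge r$. Thus $A(f)=f(0)$ is a dual functional of level $1/\kappa$, and $\ep(r)\ge1/\kappa$.

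Let $u$ and $h$ be the functions \eqref{explicit} for the radius $r$. They belong to $\E$. The difference $h-u$ is nonnegative for $|x|\ge r$, vanishes at the zeros of $V$, and equals $-1$ at the origin. By \eqref{twoquad}, $\int u=1$ and $\int h=1/\kappa$.

It remains to check that $h\ge0$ on $(-r,r)$. Put $p=\sqrt{r^2-x^2}$. We have $V/U=\pi x\cot\pi x-\pi r\cot\pi r$, so the partial fraction expansion of the cotangent gives
\[
\frac{V(x)}{U(x)\sqrt{r^2-x^2}}=S(p):=\sum_{n=1}^\infty\frac{2n^2}{n^2-r^2}\cdot\frac p{p^2+n^2-r^2}.
\]
From $1/(1-r^2)<\pi^2/3$ we get $r^2<3/4$. So $S$ is concave on $[0,r]$, by \eqref{concave}. Moreover
\[
S'(r)=2\sum_{n=1}^\infty\Bigl(\frac2{n^2}-\frac1{n^2-r^2}\Bigr)\ge0,
\]
because $r\le r_*$. Hence $0\le S(p)\le S(r)=\kappa/r$, and $h=U^2\{1-S(p)^2/S(r)^2\}\ge0$. This proves that $\ep(r)=1/\kappa$.

Now let $Q$ be as in the theorem. If $\sum1/\kappa_i\ge1$, then $\nu(Q)=0$ by Theorem \ref{thmA}. Otherwise Lemma \ref{lemTensor}, with the functional $f\mapsto f(0)$ in each variable, gives
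\[
\int F\le\Bigl(1-\sum_i\frac1{\kappa_i}\Bigr)F(0)\le1-\sum_i\frac1{\kappa_i}
\]
for every admissible $F$. Since $u_i\le1$, the relations \eqref{sieve2} show that the function \eqref{sieve} is admissible and attains this bound.\qed

\section{Proof of Theorem \ref{thmC}}

We begin by locating the minimum in \eqref{kappa}. Put $t=b^2$ and $T(t)=\sqrt t\tan\pi\sqrt t$. The expression in braces is
\[
\kappa(t)=1+(1-t)\frac{T'(t)}{T(t)}=\frac1t+\frac3{1-4t}+\sum_{m=3}^\infty(-1)^{m-1}\frac{4(1-t)}{m^2-4t},
\]
where the second form comes from the product formulas for the sine and cosine. For $0<t<\frac14$ the series is alternating with decreasing terms, so its sum lies between $7(1-t)/36$ and $4/9$. The function $1/t+3/(1-4t)$ is convex, with minimum $7+4\sqrt3=13.928\ldots$ at $t=0.1339\ldots$. Therefore $\kappa$ attains its minimum in $(0,\frac14)$, and
\begin{equation}\label{numerics}
14.07<\min\kappa<14.38 .
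\end{equation}
For $b\le0.34$ the same estimates give $\kappa(t)>14.23+0.17=14.40$. From now on $t=b^2$ is a point where the minimum is attained. Thus $b>0.34$, and $\kappa'(t)=0$, which we write as
\begin{equation}\label{critical}
(1-t)\frac{T''(t)}{T'(t)^2}=\frac1{T'(t)}+\frac{1-t}{T(t)} .
\end{equation}

Next we construct a dual functional. Put $\beta=b\tan\pi b$, $\gamma=(1-b^2)/\beta$, $s=\sinc2b$, and define the even entire functions
\[
U(z)=\frac{z\sin\pi z-\beta\cos\pi z}{z^2-b^2},\qquad V(z)=\cos\pi z+\gamma U(z).
\]
We apply Lemma \ref{lemQuad} twice, with $\theta=\pi/2$.

For $P(w)=w+\beta$ we have $|P(ix)|\cos\phi(x)=(b^2-x^2)U(x)$, and
\[
\phi(b)=\frac\pi2,\qquad\phi(1)<\frac{3\pi}2,\qquad\phi'(b)=\pi(1+s).
\]
For $P(w)=w^2+\gamma w+1$ we have $|P(ix)|\cos\phi(x)=(b^2-x^2)V(x)$, and
\[
\phi(b)=\frac\pi2,\qquad\phi(1)=\frac{3\pi}2,\qquad\phi'(b)=\pi\Bigl(1+s\,\frac{1+b^2}{1-b^2}\Bigr).
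\]
In both cases the only nodes in $(-1,1)$ are $\pm b$. The weight at $\pm b$ in the second formula is $1-1/\kappa(t)$ times the weight in the first. So, if $A(f)=(f(b)+f(-b))/(1+s)$, then
\begin{equation}\label{twoquad2}
\int f=A(f)+\sum_{U(x)=0}c_xf(x)=\Bigl(1-\frac1{\kappa(t)}\Bigr)A(f)+\sum_{V(x)=0}c'_xf(x),
\end{equation}
with positive weights $c_x,c_x'$, and with $|x|\ge1$ in both sums. Thus $A$ is a dual functional of level $1/\kappa(t)$, and $\ep(1)\ge1/\kappa(t)$.

To prove equality we study $V/U$. The zeros of $(z^2-b^2)U(z)$ are the solutions of $e^{2\pi iz}(\beta+iz)/(\beta-iz)=-1$, so they are real and simple. Denote the zeros of $U$ by $\pm x_n$, where $1<x_1<x_2<\cdots$. They solve $x\tan\pi x=\beta$. Since $b>0.34$ we have $\beta>0.618$, whereas $x\tan\pi x<0.611$ on $[1,2/\sqrt3]$. Therefore
\begin{equation}\label{firstzero}
x_n^2-1>\tfrac13\quad\text{for all } n .
\end{equation}
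We have
\[
\frac{V(z)}{U(z)}=q(z^2)+\gamma,\qquad\text{where}\quad q(\tau)=\frac{\tau-t}{T(\tau)-T(t)} .
\]
This function vanishes at $z=\pm1$. Its residue at $x_n$ is positive, because $x\tan\pi x$ has positive derivative there. On the boundary of the square $|\Re z|,|\Im z|\le m+\hh$ we have $|\tan\pi z|\ge\hh$, so $V/((1-z^2)U)=O(1/m)$ as $m\to\infty$. The residue theorem now gives
\[
\frac{V(z)}{(1-z^2)U(z)}=\sum_{n=1}^\infty\frac{e_n}{x_n^2-z^2}\quad\text{with } e_n>0 .
\]
Hence, for $|x|<1$ and $p=\sqrt{1-x^2}$,
\[
\frac{V(x)}{U(x)\sqrt{1-x^2}}=S(p):=\sum_{n=1}^\infty\frac{e_n\,p}{p^2+x_n^2-1}.
\]
By \eqref{concave} and \eqref{firstzero}, $S$ is nonnegative and concave on $[0,1]$. Now
\[
q(t)=\frac1{T'(t)},\qquad q'(t)=-\frac{T''(t)}{2T'(t)^2},\qquad\gamma=\frac{1-t}{T(t)} .
\]
So \eqref{critical} says exactly that $\tau\mapsto(q(\tau)+\gamma)/\sqrt{1-\tau}$ is stationary at $\tau=t$. By concavity, $S$ attains its maximum $S_0$ on $[0,1]$ at $p=\sqrt{1-b^2}$. It follows that
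\[
u(x)=U(x)^2,\qquad h(x)=U(x)^2+\frac{V(x)^2}{S_0^2\,(x^2-1)}
\]
form a $1$-pair with $h(\pm b)=0$. Also $u$ vanishes at the zeros of $U$, and $h-u$ vanishes at the zeros of $V$. By \eqref{twoquad2} there is equality throughout \eqref{weak}, with $\eta=1/\kappa(t)$. This proves \eqref{kappa}. The remaining assertions follow from \eqref{numerics} and Theorem \ref{thmA}.\qed

\section{Proof of Theorem \ref{thmD}}

We first prove the upper bound for $\ep(r)$. Let $\varphi$ be a real smooth function with compact support in $(0,\infty)$. Put $W(\zeta)=\int_0^\infty\varphi(s)e^{is\zeta}\dd s$, and suppose that $W(i)\ne0$. For large $r$ the function
\[
U(z)=\int_0^\infty\varphi(s)\cos\Bigl(\bigl(\pi-\tfrac sr\bigr)\sqrt{z^2-r^2}\Bigr)\dd s
\]
is real entire, of exponential type at most $\pi$. For real $|x|\ge r$ we have $U(x)^2\le M(x/r)$, where $M(\xi)=|W(\sqrt{\xi^2-1})|^2$ for $|\xi|\ge1$ and $M(\xi)=0$ otherwise. In particular $u=U^2\in\E$.

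An integrable function of bounded variation has a majorant in $\E$ whose integral exceeds its own by at most half of its total variation \cite[Section 4]{V}. Applying this to $M(x/r)$, we obtain an $r$-pair $(u,h)$ with
\[
\int h\le r\int M+O(1)=r\int_{-\infty}^\infty|W(y)|^2\frac{|y|}{\sqrt{1+y^2}}\dd y+O(1).
\]
For fixed real $\xi$ we have $e^{-2\pi r}u(\xi\sqrt r)\to\frac14W(i)^2e^{-\pi\xi^2}$. Fatou's lemma gives $\int u\ge(\frac14+o(1))W(i)^2\sqrt r\,e^{2\pi r}$, and so
\begin{equation}\label{szego}
\limsup_{r\to\infty}\frac{\ep(r)}{\sqrt r\,e^{-2\pi r}}\le\frac4{W(i)^2}\int_{-\infty}^\infty|W(y)|^2\frac{|y|}{\sqrt{1+y^2}}\dd y .
\end{equation}
By approximating $\varphi$ in $L^2(0,\infty)$, we extend \eqref{szego} to every $W$ in the Hardy space $H^2$ with $W(-\overline\zeta)=\overline{W(\zeta)}$ and $W(i)\ne0$. For $W(\zeta)=(1-i\zeta)^{-1/2}(\delta-i\zeta)^{-1/2}$, with $\delta>0$, the right side is at most $8\pi(1+\delta)$. Letting $\delta\to0$ proves the upper bound.

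For the lower bound let $(u,h)$ be any $r$-pair, with $r$ large. All estimates below are uniform in the pair. On the closed upper half plane let $y(z)=\sqrt{z^2-r^2}$, with $y(z)-z$ bounded, and put
\[
\Theta(z)=-e^{2\pi iy(z)}\,\frac{y(z)+ir}z .
\]
For real $|x|\ge r$ we have $|\Theta(x)|=1$. For real $0<|x|<r$ the value
\[
\Theta(x)=-i\,\frac{r+t(x)}x\,e^{-2\pi t(x)},\qquad t(x)=\sqrt{r^2-x^2},
\]
is purely imaginary. On the upper unit semicircle, $\Theta=O(re^{-2\pi r})$.

Let $\Gamma$ be the real line with $(-1,1)$ replaced by that semicircle, and let $f\in\E$. The function $e^{-2\pi iz}\Theta(z)$ is bounded above $\Gamma$, and $e^{2\pi iz}f(z)\in H^1$. So Cauchy's theorem gives $\int_\Gamma f\Theta^k\dd z=0$ for $k\ge1$. We also have $|f(z)|\ll\|f\|_1$ for $|\Im z|\le1$. For fixed $k$, the integral of $|\Theta|^k$ over the part of $\Gamma$ in $|z|<r$ tends to $0$ as $r\to\infty$. If $k$ is odd, the two real segments in that part contribute nothing to the real part of the contour integral. Thus
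\begin{align}
\int_{|x|\ge r}h\,\Theta^k&=o(1)\int h&&(k\ge1),\label{osc1}\\
\Re\int_{|x|\ge r}u\,\Theta^k&=O_k(e^{-3\pi r})\int u&&(k\ge3\text{ odd}).\label{osc2}
\end{align}

Fix $n\ge2$ and let $K(\vartheta)=\sum_{|k|<n}(1-|k|/n)e^{ik\vartheta}\ge0$ be the Fej\'er kernel. For $|x|\ge r$ write $\Theta(x)=e^{i\vartheta}$. As $0\le u\le h$ there,
\[
4u\sum_{\substack{0<k<n\\k\text{ odd}}}\Bigl(1-\frac kn\Bigr)\cos k\vartheta
=u\{K(\vartheta)-K(\vartheta+\pi)\}\le hK(\vartheta).
\]
We integrate over $|x|\ge r$ and use \eqref{osc1} and \eqref{osc2}. This gives
\begin{equation}\label{Y}
\int_{|x|\ge r}u\,\Re\Theta\le Y:=\frac{1+o(1)}{4(1-1/n)}\int h+C_ne^{-3\pi r}\int u .
\end{equation}

Now let $-r<\xi<r$. We apply Cauchy's theorem to $u(z)\,z\Theta(z)/(z-\xi)$, with a small indentation at $\xi$, and take real parts. The result is
\begin{equation}\label{point}
\pi\bigl(r+t(\xi)\bigr)e^{-2\pi t(\xi)}u(\xi)=\int_{|x|\ge r}u(x)\,\Re\Theta(x)\,\frac x{x-\xi}\dd x .
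\end{equation}
For $|\xi|\le r/2$ the right side is at most $Y+2|\xi|r^{-1}\int h$. Since $t(\xi)\le r-\xi^2/(2r)$, we obtain
\[
\int_{|\xi|\le r/2}u\le\frac{e^{2\pi r}}{2\pi\sqrt r}\Bigl\{(1+o(1))Y+o(1)\int h\Bigr\}.
\]
For $r/2<|\xi|<r$ we use \eqref{point} with $r+1$ in place of $r$, and get $u(\xi)\ll e^{1.8\pi r}\int h$. Finally $\int_{|\xi|\ge r}u\le\int h$. Adding the three contributions and inserting \eqref{Y}, we find that
\[
\int u\le\frac{1+o(1)}{1-1/n}\cdot\frac{e^{2\pi r}}{8\pi\sqrt r}\int h+o(1)\int u .
\]
As $n$ is arbitrary, the lower bound follows.

By Theorem \ref{thmA}, $N\ep(r)<1$ for $r>\varrho_N$ and $N\ep(r)\ge1$ for $r<\varrho_N$. Hence $\varrho_N\to\infty$ and $8\pi N\sqrt{\varrho_N}\,e^{-2\pi\varrho_N}\to1$. Taking logarithms gives \eqref{threshold}.\qed

\section*{Part III: Large Boxes and an Application}
\section{The Extremal Integral in High Dimensions}

For $0\le a\le r$ define
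\[
J(a,r)=2\pi\int_a^r\sqrt{\frac{x^2-a^2}{r^2-x^2}}\dd x .
\]
This function is homogeneous of degree one, with $J(0,r)=2\pi r$ and $J(r,r)=0$. From the identity $\int_a^r x\,\{(x^2-a^2)(r^2-x^2)\}^{-1/2}\dd x=\pi/2$ we get
\begin{equation}\label{dJ}
\frac{\pi^2a}r\le-\frac{\partial J}{\partial a}\le\pi^2 .
\end{equation}

\begin{theorem}\label{thmE}
Let $r\ge1$ and $N/r\to\infty$. Define $a\in[0,r]$ by
\[
J(a,r)=\min\{\log(N/r),\,2\pi r\}.
\]
Then
\[
\nu_N(r)^{1/N}=2a+o(r-a).
\]
\end{theorem}

Thus the best minorant loses, in effect, a layer of width $r-a$ along each face of the cube. If also $r/\log N\to\infty$, then \eqref{dJ} shows that $a/r\to1$ and $r-a\sim\pi^{-2}\log(N/r)$, which is \eqref{loss}.

Both halves of the proof use a subharmonic function of a type that is standard in Chebyshev approximation on several intervals (see \cite{EY}). For $0<b<r$ and $\Im z\ge0$ put
\[
\Phi(z)=2\pi\int_0^z\sqrt{\frac{\zeta^2-b^2}{\zeta^2-r^2}}\dd\zeta,\qquad v_{b,r}(z)=v_{b,r}(\overline z)=\Im\Phi(z),
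\]
where the square root tends to $1$ at infinity.

\begin{lemma}\label{lemPot}
The function $v=v_{b,r}$ is continuous and subharmonic on $\C$, and harmonic outside the set $\{x\in\R:|x|\le b\text{ or }|x|\ge r\}$. It has the following properties.
\begin{enumerate}
\item[(i)] For real $x$ we have $v(x)=0$ if $|x|\le b$, $v(x)=-J(b,r)$ if $|x|\ge r$, and
\[
v(x)=-2\pi\int_b^{|x|}\sqrt{\frac{t^2-b^2}{r^2-t^2}}\dd t\quad\text{if } b\le|x|\le r .
\]
\item[(ii)] $2\pi|\Im z|-J(b,r)\le v(z)\le2\pi|\Im z|$ for all $z$.
\item[(iii)] If $r-b\ge2$, then $|v(z)|\le2\pi$ for $|z-b|\le1$, and $v(z)\le-J(b,r)+O(\sqrt{r-b})$ whenever $z$ is within distance $1$ of a real $x$ with $|x|\ge r$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the real line $\Phi'$ is positive for $|x|<b$ and for $|x|>r$. It is a negative multiple of $i$ on $(b,r)$, and a positive multiple of $i$ on $(-r,-b)$. This gives (i). The normal derivative of $v$ from above is $\Re\Phi'$, which is nonnegative and vanishes for $b<|x|<r$. This gives the first assertion. Since $\Phi(z)-2\pi z$ is bounded, (ii) follows from (i) and the maximum principle. For (iii), note that $|\Phi'(z)|\le2\pi$ when $|z-b|\le1$, and that always
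\[
|\Phi'(z)|\ll1+\sqrt{r-b}\,\bigl(|z-r|^{-1/2}+|z+r|^{-1/2}\bigr).
\]
Now integrate along a segment of length at most $1$.
\end{proof}

\section{Proof of Theorem \ref{thmE}}

Write $L=\log(N/r)$ and $w=r-a$. Assume first that $2\pi r\ge(1+\delta)\log N$ for some fixed $\delta>0$. Then $J(a,r)=L$, and \eqref{dJ} gives
\[
\pi^2w\ge L\to\infty,\qquad \pi^2a\ge2\pi r-L\gg r .
\]
Fix a small $\eta>0$. In what follows $c$ denotes a positive constant which may change from line to line. It and the implied constants may depend on $\delta$ and $\eta$.

\subsection*{The lower bound}
Let $b=a-\eta w$, so that $b\ge a/2$ if $\eta$ is small. By \eqref{dJ} we have $L+cw\le J(b,r)\ll w$. We may therefore fix $\tau\in(0,1)$ with $(1-\tau)J(b,r)\ge L+cw$. Put $\psi=\hh(1-\tau)v_{b,r}$.

We use H\"ormander's theorem \cite[Theorem 4.4.2]{Hor} in one variable: if $\psi$ is subharmonic on $\C$ and $\int|f|^2e^{-\psi}<\infty$, then $\overline\partial\sigma=f$ has a solution with
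\[
\int_\C|\sigma|^2e^{-\psi}(1+|z-b|^2)^{-2}\le\int_\C|f|^2e^{-\psi}.
\]
Let $\zeta$ be a fixed smooth function, supported in the unit disc and equal to $1$ near $0$, and take $f(z)=(\overline\partial\zeta)(z-b)/(z-b)$. By Lemma \ref{lemPot}(iii) the right side is bounded. The function $g(z)=\zeta(z-b)-(z-b)\sigma(z)$ is entire, $g(b)=1$, and $\int|g|^2e^{-\psi}(1+|z-b|^2)^{-3}\ll1$. The mean value inequality gives
\[
|g(z)|^2\ll(1+|z-b|)^6\exp\Bigl(\max_{|z'-z|\le1}\psi(z')\Bigr).
\]
By Lemma \ref{lemPot}(ii), the function
\[
k_0(z)=g(z)\overline{g(\overline z)}\,\sinc^{10}\bigl(\tau(z-b)/10\bigr)
\]
has exponential type at most $\pi$, and it is nonnegative and integrable on $\R$. Poisson summation gives $\int k_0\ge k_0(b)=1$. So the probability density $k=k_0/\int k_0$ satisfies
\[
k(x)\ll(1+|x-b|)^{-4}\ \text{ on }\R,\qquad k(x)\ll e^{-L/2-cw}(1+|x-b|)^{-4}\ \text{ for }|x|\ge r,
\]
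where the second bound uses Lemma \ref{lemPot}(iii). Put
\[
G(x)=\int_x^\infty k-\int_{-\infty}^{-x}k .
\]
This function is even and of exponential type at most $\pi$, and $|G|\le1$ on $\R$. Moreover
\begin{align*}
1-G(x)&\ll(1+b-|x|)^{-3}&&\text{for }|x|\le b,\\
|G(x)|&\ll e^{-L/2-cw}(1+|x|-r)^{-3}&&\text{for }|x|\ge r .
\end{align*}
Hence $u=G^2$ and $h(x)=Ce^{-L-cw}\{\Psi_1(x-r)+\Psi_1(x+r)\}$ form an $r$-pair, for a suitable constant $C$. We have $u\le1$ and $\int u\ge2b-O(1)\gg r$. As $e^{-L}=r/N$, it follows that $N\int h/\int u\ll e^{-cw}\to0$. By \eqref{sieve2}, eventually $\nu_N(r)\ge\hh(\int u)^N$. Since $r/N\to0$, this gives
\begin{equation}\label{lower}
\nu_N(r)^{1/N}\ge2a-2\eta w-O(1).
\end{equation}

\subsection*{An identity in one variable}
Now let $b=a+\eta w$, $r'=r+\hh$, $v=v_{b,r'}$, and
\[
Z=\{x\in\R:a+2\eta w\le|x|\le r-\hh\},\qquad |Z|=2(1-2\eta)w-1 .
\]
By homogeneity and \eqref{dJ}, $J(b,r')\le J(b,r)+O(1)\le L-cw$. We may therefore fix a new $\tau>0$ with $(1+\tau)J(b,r')\le L-cw$. By Lemma \ref{lemPot}(i) we have $v\le-cw$ on $Z$.

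Let $f\in\E$, let $f_1(z)=\int_{-1/2}^{1/2}f(z+t)\dd t$, and let $x_0\in Z$. The function
\[
\log\bigl|f_1(z)\sinc^2(\tau(z-x_0))\bigr|-(1+\tau)v(z)
\]
is subharmonic outside $\{x\in\R:|x|\le b\text{ or }|x|\ge r'\}$. It is bounded above, by Lemma \ref{lemPot}(ii). The maximum principle gives
\[
|f_1(x_0)|\ll e^{-cw}\int_{|x|\le b+1/2}\frac{|f(x)|}{(1+|x-x_0|)^2}\dd x+e^{L-cw}\int_{|x|\ge r}|f| .
\]
Define
\[
\xi(x)=\bigl|Z\cap[x-\hh,x+\hh]\bigr|,\qquad
\omega(x)=\hh\,\chi_{\{|x|\le b+1/2\}}(x)\int_Z\frac{\dd x_0}{(1+|x-x_0|)^2}.
\]
Both functions take values in $[0,1]$, and $\int\omega\le\int\xi=|Z|$. For large $w$ their supports are disjoint subsets of $[-r,r]$. Integrating the last inequality over $x_0\in Z$, we get for large $w$
\[
\Bigl|\int f\xi\Bigr|\le\theta\int|f|\,\omega+K\int_{|x|\ge r}|f|,\qquad\text{where }\theta=e^{-cw},\quad K=\frac Nr .
\]
By the Hahn-Banach theorem there is a measurable $s:\R\to[-1,1]$ such that $\int f\xi=\theta\int f\omega s+K\int_{|x|\ge r}fs$ for all $f\in\E$. Let $s^\pm$ be the positive and negative parts of $s$, and put
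\[
\alpha_1=\xi+\theta\omega s^-,\qquad\alpha_2=\omega s^+,\qquad\alpha_0=\chi_{[-r,r]}-\alpha_1-\alpha_2 .
\]
These functions are nonnegative, and
\begin{equation}\label{move}
\int f\alpha_1=\theta\int f\alpha_2+K\int_{|x|\ge r}fs\qquad\text{for all } f\in\E .
\end{equation}
Their integrals $m_i$ satisfy $m_0+m_1+m_2=2r$ and $m_2\le|Z|\le m_1$.

\subsection*{The upper bound}
Let $F$ be admissible for $(-r,r)^N$. We may assume that $F$ is invariant under permutations of the coordinates. Expand $\prod_{i=1}^N(\alpha_0+\alpha_1+\alpha_2)(x_i)$, and let $A_{j,k}$ be the integral of $F$ against the sum of the terms with $j$ factors $\alpha_1$ and $k$ factors $\alpha_2$. In the same way, expand
\[
N\chi_{\{|x_1|\ge r\}}\prod_{i=2}^N(\alpha_0+\alpha_1+\alpha_2)(x_i),
\]
and let $B_{j,k}\ge0$ be the integral of $-F$ against the corresponding sum. As $F\le0$ outside the cube,
\begin{equation}\label{AB}
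\int F\le\sum_{j,k}A_{j,k}-\sum_{j,k}B_{j,k}.
\end{equation}
By symmetry, $A_{j,k}$ is $N!/(j!\,k!\,(N-j-k)!)$ times a single integral, and $B_{j,k}$ is $N!/(j!\,k!\,(N-1-j-k)!)$ times a single integral. Applying \eqref{move} in the first variable, and using $|s|\le1$, we obtain
\begin{equation}\label{rec}
jA_{j,k}\le\theta(k+1)A_{j-1,k+1}+KB_{j-1,k}\qquad(j\ge1).
\end{equation}

Call $(j,k)$ {\it large} if $j\ge2K+2\theta(k+1)$. Define numbers $c_{j,k}$ by induction on $k$ as follows. If $k\ge1$ and $(j+1,k-1)$ is large, let
\[
c_{j,k}=1+\frac{\theta k}{j+1}\,c_{j+1,k-1},
\]
and otherwise let $c_{j,k}=1$. Then $1\le c_{j,k}\le2$. For large $(j,k)$, multiplying \eqref{rec} by $c_{j,k}/j$ gives
\[
c_{j,k}A_{j,k}\le(c_{j-1,k+1}-1)A_{j-1,k+1}+B_{j-1,k}.
\]
We sum over the large pairs and compare with \eqref{AB}. This gives
\[
\int F\le\sum_{(j,k)\text{ not large}}c_{j,k}A_{j,k}
\le2\sum_{(j,k)\text{ not large}}\frac{N!\,m_1^j\,m_2^k\,m_0^{N-j-k}}{j!\,k!\,(N-j-k)!},
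\]
where the second step uses $F\le1$. Fix $\lambda>0$. In the last sum we may insert the factor $\exp\lambda(2K+2\theta(k+1)-j)\ge1$ and then sum over all pairs. Therefore
\[
\nu_N(r)\le2e^{2\lambda(K+\theta)}\bigl(m_0+e^{-\lambda}m_1+e^{2\lambda\theta}m_2\bigr)^N .
\]
Since $K/N=1/r$ and $\theta\to0$, we conclude that
\begin{equation}\label{upper}
\nu_N(r)^{1/N}\le2r-2(1-e^{-\lambda})(1-2\eta)w+o(w).
\end{equation}
Letting $\eta\to0$ and $\lambda\to\infty$ in \eqref{lower} and \eqref{upper} proves the theorem when $2\pi r\ge(1+\delta)\log N$.

By passing to subsequences, it remains to treat the case where $2\pi r/\log N$ tends to a limit $\ell\le1$. If $\ell<1$, then eventually $a=0$, and $\nu_N(r)=0$ by \eqref{threshold}. If $\ell=1$, then $J(a/r,1)\to2\pi$, so $a=o(r)$. For $\delta>0$ the case already proved gives
\[
\nu_N(r)^{1/N}\le\nu_N\bigl((1+\delta)r\bigr)^{1/N}=\bigl(2(1+\delta)a_\delta+o(1)\bigr)r,
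\]
where $J(a_\delta,1)=2\pi/(1+\delta)$. Since $a_\delta\to0$ as $\delta\to0$, we get $\nu_N(r)^{1/N}=o(r)$, as required.\qed

\section{Holes in Cubature Formulas}

In number theory, box minorants are used to show that a set with small exponential sums must meet a given box \cite{BMV,CEGK}. We finish with the sharp form of this principle in the case where the sums vanish.

Let $H$ be a positive integer. A probability measure $\mu$ on $\R^N/\Z^N$ is a {\it cubature formula of order $H$} if $\widehat\mu(k)=0$ whenever $k\in\Z^N$ and $0<\max|k_i|<H$. Let $\ell_N(H)$ be the supremum of the side lengths of the open cubes, parallel to the axes, that have measure zero for some such $\mu$. Upper bounds for the holes in such formulas are discussed in \cite{K}.

\begin{corollary}\label{corCub}
For all $N$ and $H$ we have $\ell_N(H)\le2\varrho_N/H$, and $H\ell_N(H)\to2\varrho_N$ as $H\to\infty$. In particular, the best constant in this inequality is asymptotic to $\pi^{-1}\log N$.
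\end{corollary}

\begin{proof}
By translation it is enough to consider the cubes $Q/H$, where $Q=(-r,r)^N$. If $r>\varrho_N$, take an admissible $F$ with $\int F>0$. Then $\sum_{m\in\Z^N}F(H(x+m))$ is a trigonometric polynomial of degree less than $H$ in each variable. It has positive mean, and it is nonpositive outside $Q/H$. Integrating it against $\mu$ shows that $\mu(Q/H)>0$.

Now let $r<\varrho_N$, and suppose that for infinitely many $H$ every cubature formula of order $H$ gives positive mass to $Q/H$. The moments of the probability measures on the complement of $Q/H$ form a compact convex set. Separating from it the moments of Lebesgue measure, we get a real trigonometric polynomial $P$, of degree less than $H$ in each variable, which has positive mean and is nonpositive outside $Q/H$. Normalize it so that $\max|P|=1$. Then
\[
1\le(2H)^N\int_{\R^N/\Z^N}|P|\le2(2H)^N\int_{Q/H}P^+ .
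\]
So $F_H(x)=P(x/H)$ satisfies $\int_QF_H^+\ge2^{-N-1}$. By Bernstein's inequality, a subsequence of the $F_H$ converges locally uniformly to a bounded function $F\not\equiv0$. This function has spectrum in $[-1,1]^N$ and is nonpositive outside $Q$. By Fatou's lemma it is integrable, and $\int F\ge0$.

Choose $\delta>0$ with $(1+\delta)r<\varrho_N$, and a nonnegative Schwartz function $\psi$ with integral $1$ and spectrum in $[-\delta,\delta]^N$. For each $y$, the function $x\mapsto F(x)\psi(y-x)$ becomes admissible for $(1+\delta)Q$ after a dilation and multiplication by a positive constant. Hence $F*\psi\le0$ everywhere. Since $\int F*\psi\ge0$, we get $F*\psi=0$, and so $\widehat F$ vanishes near the origin.

Thus the Fourier transform of the nonnegative function $-F\chi_{\R^N\setminus Q}$ agrees near the origin with the entire function $\widehat{F\chi_Q}$. If the Fourier transform of a finite positive measure on $\R$ agrees near $0$ with an entire function, then the two agree on $\R$ \cite[Section 7.1]{Lu}. Applying this on each line through the origin gives $\widehat F\equiv0$, a contradiction. Therefore $\ell_N(H)\ge2r/H$ for all large $H$. The last assertion follows from \eqref{threshold}.
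\end{proof}

\end{document}
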